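\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Parabolic power concavity\\ and the Stefan problem in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the shape of the solid phase in the one-phase Stefan problem
\begin{equation}
\tag{$P$}
\left\{
\begin{array}{ll}
\partial_t(\theta+L\chi_{\{\theta>0\}})=\Delta\theta & \mbox{in}\quad\Omega\times(0,\infty),\vspace{3pt}\\
\theta(x,t)=1 & \mbox{on}\quad\partial\Omega\times(0,\infty),\vspace{3pt}\\
\theta(x,0)=0 & \mbox{in}\quad\Omega,
\end{array}
\right.
\end{equation}
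where $\Omega$ is any bounded convex domain in ${\bf R}^n$ and $L>0$.
We prove that the square root of the melting time is a strictly concave function in $\Omega$.
Hence the solid stays convex and smooth until it disappears, and it disappears at a single point.
The total melting time satisfies a Brunn-Minkowski inequality, with equality only for homothetic domains.
The concavity extends to a class of degenerate diffusion equations which contains the porous medium equation.
\end{abstract}

\section{Introduction}
Let $\Omega$ be a bounded convex domain in ${\bf R}^n$ $(n\ge2)$, $D:=\Omega\times(0,\infty)$, and $L>0$.
The subject of this paper is the one-phase Stefan problem
\begin{eqnarray}
\label{eq:1.1}
 & & \partial_t(\theta+L\chi_{\{\theta>0\}})=\Delta\theta\quad\mbox{in}\quad D,\\
\label{eq:1.2}
 & & \theta=1\quad\mbox{on}\quad\partial\Omega\times(0,\infty),
 \qquad
 \theta+L\chi_{\{\theta>0\}}=0\quad\mbox{on}\quad\Omega\times\{0\}.
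\end{eqnarray}
It describes a block of ice, initially at the melting temperature, whose outer wall is kept warm.
With the phases exchanged, it is the classical model for the inward solidification of a casting.
We write
$$
I(t):=\{x\in\Omega:\theta(x,t)=0\},\qquad
s(x):=\sup\{t:x\in I(t)\},\qquad
T(\Omega):=\sup_{\Omega}s
$$
for the ice at time $t$, the melting time of the point $x$, and the total melting time.
The basic question about \eqref{eq:1.1} and \eqref{eq:1.2} is geometric:
can a convex block lose its convexity, form necks, or break into pieces while it melts?
We show that the answer is negative in every dimension, because $\sqrt{s}$ is strictly concave.
\vspace{5pt}

We use the following terminology, taken from \cite{IS}.
\begin{definition}
\label{Definition:1.1}
Let $p>0$. A nonnegative function $g$ on a convex set is called $p$\,-concave if $g^p$ is concave.
A nonnegative function $u$ on $\overline D$ is called parabolically $p$\,-concave
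if $u(x,\tau^2)^p$ is concave with respect to $(x,\tau)\in\overline D$.
\end{definition}
Makar-Limanov \cite{ML} for $n=2$ and Kennington \cite{Ken} for all $n$ proved that
the torsion function of a convex domain is $(1/2)$\,-concave.
Ishige and Salani found the parabolic counterpart, which is the starting point of this paper.
Here and below $\partial D$ is the parabolic boundary of $D$.
\begin{theorem} {\rm \cite[Theorem~1.2]{IS}}.
\label{Theorem:1.1}
If $u\in C^{2,1}(D)\cap C(\overline D)$ satisfies $\partial_tu=\Delta u+1$ in $D$ and $u=0$ on $\partial D$,
then $u$ is parabolically $(1/2)$\,-concave in $\overline D$.
\end{theorem}
Their method was later extended to solutions in different domains \cite{IS2} and to fully nonlinear operators \cite{ILS}.
See \cite{Zhang} for a recent survey of the elliptic theory.

For free boundary problems, convexity of the coincidence set in the stationary case
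goes back to Friedman and Phillips \cite{FP} and Kawohl \cite{Kaw}.
The parabolic results that we know of concern the opposite geometry, in which the set $\{\theta>0\}$ is the convex one.
In that geometry root concavity of the pressure is preserved by the porous medium equation \cite{DHL},
and space-time convexity holds for obstacle-type problems outside a convex body \cite{JS}.
On the other hand, Chau and Weinkove \cite{CW} showed that the Stefan problem
preserves neither log-concavity nor $p$\,-concavity with $0<p<1/2$ of the temperature.

The extinction of the inner phase has been described for balls \cite{HV}
and, by formal asymptotics, for other shapes \cite{MKR}.
Many kinds of singular behavior can occur in the Stefan problem (see \cite{AHV}),
and the break-up of the inner phase has been studied in the quasi-static limit \cite{EE}.
The best general result on singularities is due to Figalli, Ros-Oton and Serra \cite{FRS}:
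the singular set has parabolic Hausdorff dimension at most $n-1$,
and for $n=3$ the free boundary is smooth at almost every time.
We know of no earlier proof that the ice remains even connected for every convex $\Omega$.
\vspace{5pt}

Our answer is the following theorem. No smoothness, strict convexity or symmetry of $\Omega$ is required.
\begin{theorem}
\label{Theorem:1.2}
Let $\Omega$ be a bounded convex domain in ${\bf R}^n$, $L>0$, and $\theta$ the solution of \eqref{eq:1.1} and \eqref{eq:1.2}.
\begin{itemize}
  \item[{\rm (i)}] The function $\sqrt{s}$ is strictly concave in $\Omega$;
  \item[{\rm (ii)}] For $0<t<T(\Omega)$, the set $I(t)$ is a strictly convex body with $C^\infty$ boundary;
  \item[{\rm (iii)}] The set $I(T(\Omega))$ consists of one point $x_*$,
  and $(x_*,T(\Omega))$ is the only singular point of the free boundary.
\end{itemize}
\end{theorem}
The exponent $1/2$ cannot be increased for any $\Omega$ (Proposition~\ref{Proposition:5.1}).
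The proof also gives two inequalities of Brunn-Minkowski type.
\begin{corollary}
\label{Corollary:1.1}
Let $L>0$ be fixed.
\begin{itemize}
  \item[{\rm (i)}] For all bounded convex domains $\Omega_0$, $\Omega_1$ and all $\lambda\in(0,1)$,
  $$
  T\big((1-\lambda)\Omega_0+\lambda\Omega_1\big)^{1/2}\ge(1-\lambda)T(\Omega_0)^{1/2}+\lambda T(\Omega_1)^{1/2}.
  $$
  Equality holds if and only if $\Omega_0$ and $\Omega_1$ are homothetic;
  \item[{\rm (ii)}] The function $|I(\tau^2)|^{1/n}$ is concave for $0<\tau\le T(\Omega)^{1/2}$.
\end{itemize}
\end{corollary}

The key idea comes from \cite{IS}, which develops the envelope method of \cite{ALL}:
one forms a concave envelope in the variables $(x,\sqrt t)$, proves that it is a subsolution, and concludes by comparison.
We apply it not to the temperature but to
$$
u(x,t):=\int_0^t(1-\theta(x,t'))\,dt',
$$
a variant of the transform of Duvaut \cite{Duv}.
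The ice is the set where $\sqrt{u(x,\tau^2)}$ touches the \emph{linear} function $\tau$,
so the concavity of the former function controls the free boundary.
The equation for $u$ is nonlinear and discontinuous in $\partial_tu$,
and we find that the envelope respects it under a simple condition on the enthalpy.
The uniqueness of the last point needs a separate argument, because it is a singular point of the free boundary.
There we use a strong maximum principle in doubled variables, with a barrier built from a power of $t-u$.
\medskip

Section~2 contains the notion of solution, a comparison principle, and known facts on the Stefan problem.
The main theorem, for a general enthalpy, is stated and proved in Section~3.
Section~4 derives the concavity of the melting time.
In Section~5 we treat the equality case for the Stefan problem, prove Theorem~\ref{Theorem:1.2} and Corollary~\ref{Corollary:1.1},
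discuss optimality, and give an application to the porous medium equation.

\section{Preliminaries}
We write $\nabla$ and $\Delta$ for derivatives in the space variables, and ${\sf D}$ for the gradient in all variables.
Let $\beta:[0,1]\to[0,\infty)$ be continuous and non-decreasing. Consider
$$
\partial_te=\Delta\theta\quad\mbox{in}\quad D,\qquad
\theta=1\quad\mbox{on}\quad\partial\Omega\times(0,\infty),\qquad
e=0\quad\mbox{on}\quad\Omega\times\{0\},
$$
where the enthalpy $e$ equals $\beta(\theta)$ if $\theta>0$ and lies in $[0,\beta(0)]$ if $\theta=0$.
The Stefan problem corresponds to $\beta(\theta)=L+\theta$.
Integration in time gives $-\Delta u=e$, which leads to the following definition.
\begin{definition}
\label{Definition:2.1}
A function $u\in C(\overline D)\cap C^1(D)$ is a $\beta$-solution in $\Omega$ if
$u=0$ on $\partial D$, $0\le\partial_tu\le1$ in $D$, and, for every $t>0$,
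\begin{equation}
\label{eq:2.1}
0\le-\Delta u(\cdot,t)\le\beta(1-\partial_tu(\cdot,t))\quad\mbox{in}\quad\Omega
\end{equation}
in the sense of distributions, with equality on the right in the open set $\{\partial_tu(\cdot,t)<1\}$.
\end{definition}
A $\beta$-solution has the following properties.
\begin{itemize}
  \item[(a)] $0\le u\le t$, and $t-u$ is non-decreasing in $t$;
  \item[(b)] $u(\cdot,t)\in W^{2,r}_{\rm loc}(\Omega)$ for all $r<\infty$, and $u$ is bounded in $D$ by the maximum principle;
  \item[(c)] For $k>0$ and $x_0\in{\bf R}^n$, the function $k^2u((x-x_0)/k,t/k^2)$ is a $\beta$-solution in $x_0+k\Omega$.
\end{itemize}
We put
\begin{equation}
\label{eq:2.2}
\begin{array}{ll}
v(x,\tau):=\sqrt{u(x,\tau^2)},\qquad & s(x):=\max\{t\ge0:u(x,t)=t\},\vspace{5pt}\\
I(t):=\{x\in\Omega:s(x)\ge t\}, & T(\Omega):=\displaystyle\max_{\overline\Omega}s.
\end{array}
\end{equation}
The function $s$ is bounded, upper semicontinuous, and zero on $\partial\Omega$.
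In particular $I(t)$ is compact for $t>0$. By (a),
\begin{equation}
\label{eq:2.3}
v(x,\tau)\le\tau,\quad\mbox{with equality if and only if}\quad\tau\le\sqrt{s(x)}.
\end{equation}

We need the following comparison principle of viscosity type.
\begin{lemma}
\label{Lemma:2.1}
Let $u$ be a $\beta$-solution in $\Omega$. Let $\Omega'\subset\Omega$ be a domain, $D':=\Omega'\times(0,\infty)$,
and $z$ an upper semicontinuous function on $\overline{D'}$ with $z\le u$ on $\partial D'$.
Assume that near each $(x_*,t_*)\in D'$ with $z(x_*,t_*)>u(x_*,t_*)$ there is a $C^1$-function $\Phi$ such that
\begin{itemize}
  \item[{\rm (i)}] $\Phi\le z$, with equality at $(x_*,t_*)$;
  \item[{\rm (ii)}] $\zeta:=\partial_t\Phi(x_*,t_*)\in[0,1]$;
  \item[{\rm (iii)}] $-\Delta\Phi(\cdot,t_*)\le g$ near $x_*$ in the sense of distributions,
  where $g$ is continuous and $g(x_*)\le\beta(1-\zeta)$.
\end{itemize}
Then $z\le u$ in $D'$.
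\end{lemma}
{\bf Proof.}
Suppose not, and take $R$ with $\Omega\subset B(0,R)$.
For suitable $t_1$, $\epsilon>0$, the function $z-u-\epsilon(t+R^2-|x|^2)$ has a positive maximum over $\overline{\Omega'}\times[0,t_1]$.
It is attained at some $(x_*,t_*)\in D'$ where $z>u$.
By (i), $\Phi-u-\epsilon(t-|x|^2)$ has a local maximum at $(x_*,t_*)$ relative to $\{t\le t_*\}$.
Hence $\partial_tu(x_*,t_*)\le\zeta-\epsilon<1$.
Thus equality holds on the right of \eqref{eq:2.1} near $x_*$, and
$$
\Delta(\Phi-u+\epsilon|x|^2)\ge\beta(1-\partial_tu)-g+2n\epsilon\quad\mbox{near $x_*$, at $t=t_*$.}
$$
The right-hand side is continuous, and it is at least $2n\epsilon$ at $x_*$ by (iii) and the monotonicity of $\beta$.
A strictly subharmonic function has no local maximum, so we have a contradiction.
$\Box$\vspace{5pt}

Taking $z=\Phi=u'$, we obtain:
\begin{itemize}
  \item[(d)] If $u'$ is a $\beta$-solution in $\Omega'\subset\Omega$, then $u'\le u$ in $\overline{D'}$.
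  In particular, $\beta$-solutions are unique.
\end{itemize}

We next recall the standard theory of \eqref{eq:1.1} and \eqref{eq:1.2} (see \cite{FK}, \cite{F}, and \cite{FRS}).
The weak solution is $\theta=\partial_tw$, where $w\in C(\overline D)$ solves the obstacle problem
$$
\min\{\partial_tw-\Delta w+L,\,w\}=0\quad\mbox{in}\quad D,\qquad w=t\quad\mbox{on}\quad\partial D.
$$
One has $0\le\theta\le1$ and $\nabla^2w\in L^\infty_{\rm loc}(D)$,
and $\theta$ is continuous in $D$ by a theorem of Caffarelli and Friedman \cite{CF}.
Therefore $w\in C^1(D)$, ${\sf D}w=0$ on $\{w=0\}\cap D$, and, for each $t>0$,
\begin{equation}
\label{eq:2.4}
\Delta w=(L+\theta)\chi_{\{w>0\}}\quad\mbox{a.e. in}\quad\Omega.
\end{equation}
So $u=t-w$ is the $\beta$-solution with $\beta(\theta)=L+\theta$.
We shall use three more facts.
\begin{itemize}
  \item[(e)] On each compact subset of $D$ we have $|\nabla w|^2\le C_0w$ for some constant $C_0$.
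  This follows from $w\ge0$ and the local boundedness of $\nabla^2w$.
  \item[(f)] If $(x,t)\in D$ lies in the closure of $\{w>0\}$ and $0<r<\mbox{dist}(x,\partial\Omega)$, then
  $$
  \max_{|y|=r}w(x+y,t)\ge\frac{L}{2n}r^2.
  $$
  If $w(x,t)>0$, apply the maximum principle to $w(x+y,t)-L|y|^2/2n$ in the set where $w>0$.
  The general case follows by continuity. Since $w\le t$, we get $s(x)\ge L\,\mbox{dist}(x,\partial\Omega)^2/2n>0$ in $\Omega$.
  \item[(g)] In $\{w>0\}\cap D$ the function $w$ is smooth and $0<\theta<1$.
  Indeed, $\theta$ is caloric there. If $\theta(x,t)\in\{0,1\}$ for some $t>s(x)$,
  then $\theta$ is constant on $\{x\}\times(s(x),t]$ by the strong maximum principle.
  This is incompatible with $\theta(x,s(x))=0$ and $w(x,t)>0$.
\end{itemize}
By (g), the definitions in \eqref{eq:2.2} agree with those of Section~1, and $\partial_\tau v>0$ and $v>0$ in $D$.

\section{Main theorem}
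Throughout this section and the next two, $\Omega_0$ and $\Omega_1$ are bounded convex domains and
\begin{equation}
\label{eq:3.1}
\lambda_0,\lambda_1>0,\qquad\lambda_0+\lambda_1=1,\qquad\Omega=\lambda_0\Omega_0+\lambda_1\Omega_1.
\end{equation}
Objects associated with $\Omega_j$ carry the index $j$, and sums run over $j=0,1$.
We write $X=(x,\tau)$ and $X_j=(x_j,\tau_j)$.
The following envelope is the two-domain version (see \cite{IS2}) of the one in \cite{IS}.
\begin{definition}
\label{Definition:3.1}
Let $u_j$ be a $\beta$-solution in $\Omega_j$, $j=0,1$. For $X\in\overline D$, put
\begin{equation}
\label{eq:3.2}
\tilde v(X):=\max\Big\{\sum\lambda_jv_j(X_j)\,:\,X_j\in\overline{D_j},\ \ X=\sum\lambda_jX_j\Big\}.
\end{equation}
The function $\tilde u(x,t):=\tilde v(x,\sqrt t)^2$ is called the parabolic envelope of $u_0$ and $u_1$.
\end{definition}
By compactness, the maximum is attained and $\tilde v$ is upper semicontinuous.
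If $X\in\partial D$, then $X_j\in\partial D_j$ for both $j$. Hence $\tilde u=0$ on $\partial D$.
\begin{theorem}
\label{Theorem:3.1}
Assume \eqref{eq:3.1}, and let $u$, $u_0$, $u_1$ be $\beta$-solutions in $\Omega$, $\Omega_0$, $\Omega_1$, respectively.
Assume that
\begin{equation}
\label{eq:3.3}
\mbox{$(1-\theta)\beta(\theta)$ is concave with respect to $\theta\in[0,1]$.}
\end{equation}
Then $\tilde u\le u$ in $\overline D$, that is,
\begin{equation}
\label{eq:3.4}
v(\lambda_0X_0+\lambda_1X_1)\ge\lambda_0v_0(X_0)+\lambda_1v_1(X_1),\qquad X_j\in\overline{D_j}.
\end{equation}
In particular, every $\beta$-solution in a bounded convex domain is parabolically $(1/2)$\,-concave.
\end{theorem}
The proof rests on two lemmas. The first one keeps the optimal points away from the boundary.
In \cite{IS} this is done with a growth condition, which fails at the exponent $1/2$. We use the scaling instead.
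\begin{lemma}
\label{Lemma:3.1}
Under the assumptions of Theorem~{\rm\ref{Theorem:3.1}}, let $X\in D$ satisfy $\tilde v(X)>v(X)$,
and let $X_0$, $X_1$ attain the maximum in \eqref{eq:3.2}.
Then $X_j\in D_j$ and $v_j(X_j)>0$ for $j=0,1$, and
\begin{equation}
\label{eq:3.5}
{\sf D}v_0(X_0)={\sf D}v_1(X_1).
\end{equation}
\end{lemma}
{\bf Proof.}
Suppose that $v_0(X_0)=0$. Since $\lambda_0x_0+\lambda_1\Omega_1\subset\Omega$, properties (c) and (d) give
$v(x,\lambda_1\tau_1)\ge\lambda_1v_1(X_1)$.
As $\tau\ge\lambda_1\tau_1$ and $v$ is non-decreasing in $\tau$, we obtain
$v(X)\ge\lambda_1v_1(X_1)=\tilde v(X)$, a contradiction.
Thus $v_0(X_0)>0$, and likewise $v_1(X_1)>0$.
So $X_j\in D_j$ and $v_j$ is of class $C^1$ near $X_j$.
Now \eqref{eq:3.5} is the first order condition for the maximum in \eqref{eq:3.2}.
$\Box$
\begin{lemma}
\label{Lemma:3.2}
Under the assumptions of Theorem~{\rm\ref{Theorem:3.1}}, let $(x_*,t_*)\in D$ satisfy $\tilde u(x_*,t_*)>u(x_*,t_*)$.
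Then there is a function $\Phi$ with properties {\rm (i)--(iii)} of Lemma~{\rm\ref{Lemma:2.1}} for $z=\tilde u$.
\end{lemma}
{\bf Proof.}
Put $\tau_*=\sqrt{t_*}$, and let $X_0$, $X_1$ attain the maximum in \eqref{eq:3.2} for $X=(x_*,\tau_*)$.
Denote the common gradient in \eqref{eq:3.5} by $(\xi,p)\in{\bf R}^n\times[0,\infty)$.
As in \cite{Ken} and \cite{IS}, we move the two points with speeds proportional to the values of $v_j$. Put
\begin{equation}
\label{eq:3.6}
\hat v:=\sum\lambda_jv_j(X_j),\qquad a_j:=\frac{v_j(X_j)}{\hat v},
\end{equation}
$$
\Psi(x,\tau):=\sum\lambda_jv_j\big(x_j+a_j(x-x_*),\,\tau_j+\tau-\tau_*\big),
\qquad\Phi(x,t):=\Psi(x,\sqrt t)^2.
$$
Since $\sum\lambda_ja_j=1$, we have $\Psi\le\tilde v$ near $(x_*,\tau_*)$, with equality at this point.
This is (i). Moreover ${\sf D}\Psi(x_*,\tau_*)=(\xi,p)$. Hence
$$
\zeta:=\partial_t\Phi(x_*,t_*)=\frac{p\hat v}{\tau_*},
\qquad
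\zeta_j:=\partial_tu_j(x_j,\tau_j^2)=\frac{p\,v_j(X_j)}{\tau_j}.
$$
The numbers $\mu_j:=\lambda_j\tau_j/\tau_*$ satisfy
\begin{equation}
\label{eq:3.7}
\sum\mu_j=1,\qquad\lambda_ja_j\zeta=\mu_j\zeta_j,\qquad\zeta=\sum\mu_j\zeta_j.
\end{equation}
Since $\zeta_j\in[0,1]$, we get (ii).

By \eqref{eq:2.1}, on each time level near $X_j$ we have
$$
-\Delta v_j\le\frac{\beta(1-\partial_tu_j)+2|\nabla v_j|^2}{2v_j}\quad\mbox{a.e.},
$$
and the right-hand side is continuous.
Since $\Delta\Phi=2\Psi\Delta\Psi+2|\nabla\Psi|^2$, it follows that $-\Delta\Phi(\cdot,t_*)\le g$ near $x_*$, where $g$ is continuous and
$$
g(x_*)=\hat v\sum\lambda_ja_j^2\,\frac{\beta(1-\zeta_j)+2|\xi|^2}{v_j(X_j)}-2|\xi|^2
=\sum\lambda_ja_j\,\beta(1-\zeta_j).
$$
If $p=0$, then $\zeta=\zeta_j=0$ and $g(x_*)=\beta(1-\zeta)$.
If $p>0$, then $\zeta>0$, and \eqref{eq:3.7} and \eqref{eq:3.3} give
$$
\zeta g(x_*)=\sum\mu_j\,\zeta_j\beta(1-\zeta_j)\le\zeta\beta(1-\zeta).
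$$
So (iii) holds in both cases.
$\Box$\vspace{5pt}
\newline
{\bf Proof of Theorem~\ref{Theorem:3.1}.}
The function $\tilde u$ is upper semicontinuous and vanishes on $\partial D$.
Lemmas~\ref{Lemma:3.2} and \ref{Lemma:2.1} yield $\tilde u\le u$, which is \eqref{eq:3.4}.
For the last assertion take $\Omega_0=\Omega_1=\Omega$.
$\Box$
\begin{remark}
\label{Remark:3.1}
Condition \eqref{eq:3.3} holds whenever $\beta$ is concave, since the product of a non-increasing and a non-decreasing
nonnegative concave function is concave.
The choice $\beta(\theta)=\theta$ gives Theorem~{\rm\ref{Theorem:1.1}}.
For constant $\beta$, the function $u(\cdot,t)$ solves a stationary obstacle problem at each time.
\end{remark}

\section{Concavity of melting time}
Theorem~\ref{Theorem:3.1} passes to the free boundary because the obstacle in \eqref{eq:2.3} is linear.
\begin{theorem}
\label{Theorem:4.1}
Under the assumptions of Theorem~{\rm\ref{Theorem:3.1}},
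\begin{equation}
\label{eq:4.1}
\sqrt{s(\lambda_0x_0+\lambda_1x_1)}\ge\lambda_0\sqrt{s_0(x_0)}+\lambda_1\sqrt{s_1(x_1)},
\qquad x_j\in\overline{\Omega_j},
\end{equation}
and
\begin{equation}
\label{eq:4.2}
T(\Omega)^{1/2}\ge\lambda_0T(\Omega_0)^{1/2}+\lambda_1T(\Omega_1)^{1/2}.
\end{equation}
In particular, $s$ is $(1/2)$\,-concave, every $I(t)$ is convex,
and $|I(\tau^2)|^{1/n}$ is concave for $0<\tau\le T(\Omega)^{1/2}$.
\end{theorem}
{\bf Proof.}
Put $\tau_j=\sqrt{s_j(x_j)}$, so that $v_j(X_j)=\tau_j$, and let $X=\sum\lambda_jX_j$.
By \eqref{eq:3.4} we have $v(X)\ge\tau$, and \eqref{eq:2.3} gives \eqref{eq:4.1}.
Choosing $x_j$ to be a maximum point of $s_j$, we get \eqref{eq:4.2}.
For $\Omega_0=\Omega_1=\Omega$, inequality \eqref{eq:4.1} says that $\sqrt s$ is concave. Hence
\begin{equation}
\label{eq:4.3}
\lambda_0I(\tau_0^2)+\lambda_1I(\tau_1^2)\subset I\big((\lambda_0\tau_0+\lambda_1\tau_1)^2\big).
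\end{equation}
The last assertion follows from the classical Brunn-Minkowski inequality
$|\lambda_0A+\lambda_1B|^{1/n}\ge\lambda_0|A|^{1/n}+\lambda_1|B|^{1/n}$ for nonempty compact sets $A$ and $B$.
$\Box$
\begin{remark}
\label{Remark:4.1}
By \eqref{eq:4.3}, the support function of $I(\tau^2)$ is concave in $\tau$.
Thus, if $V$ is the inward speed of the supporting hyperplane of $I(t)$ with a fixed normal, then $\sqrt t\,V$ is non-decreasing.
This is a Harnack inequality for the front.
\end{remark}

\section{Applications}
We first take $\beta(\theta)=L+\theta$ with $L>0$, which satisfies \eqref{eq:3.3}.
Assume \eqref{eq:3.1}. For $Y=(X_0,X_1)\in D_0\times D_1$, we write $X=\sum\lambda_jX_j\in D$ and
$$
Z(Y):=v(X)-\lambda_0v_0(X_0)-\lambda_1v_1(X_1).
$$
Then $Z\in C^1(D_0\times D_1)$, and $Z\ge0$ by Theorem~\ref{Theorem:3.1}.
We call $X$ \emph{liquid} if $v(X)<\tau$, and similarly for $X_j$.
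The next theorem identifies the equality case, on the free boundary as well as in the liquid.
\begin{theorem}
\label{Theorem:5.1}
Let $Y\in D_0\times D_1$ satisfy $Z(Y)=0$. If $X$ is liquid or is a limit of liquid points, then
\begin{equation}
\label{eq:5.1}
\frac{\Omega_0-x_0}{\tau_0}=\frac{\Omega_1-x_1}{\tau_1}.
\end{equation}
\end{theorem}
We need two lemmas. With $a_j=a_j(Y)$ as in \eqref{eq:3.6}, put
$$
A(Y)y:=\big((a_0y,0),(a_1y,0)\big),\qquad y\in{\bf R}^n.
$$
Replacing $Y$ by $Y+A(Y)y$ moves $X$ to $(x+y,\tau)$.
\begin{lemma}
\label{Lemma:5.1}
For each compact set ${\cal K}\subset D_0\times D_1$ there is a constant $C$ with the following property.
If $Y\in{\cal K}$ and $X$ is liquid, then $\Delta_yZ(Y+A(Y)y)\le h(y)$ near $y=0$ in the sense of distributions,
where $h$ is continuous and
\begin{equation}
\label{eq:5.2}
h(0)\le-\frac{\partial_\tau v(X)}{2}\sum\lambda_j\tau_j\Big(\frac{a_j}{\tau_j}-\frac1\tau\Big)^2
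+C\big(Z(Y)+|{\sf D}Z(Y)|\big).
\end{equation}
\end{lemma}
{\bf Proof.}
Put
$$
E[v]:=\frac{\partial_\tau v}{2\tau}-\frac{1+L+2|\nabla v|^2}{2v}.
$$
By \eqref{eq:2.4} we have $\Delta v=E[v]$ at liquid points, and $\Delta v_j\ge E[v_j]$ a.e.\ on every time level.
So we can take
$$
h(y)=E[v](x+y,\tau)-\sum\lambda_ja_j^2E[v_j](x_j+a_jy,\tau_j).
$$
The gradient of $Z$ with respect to $X_j$ is $\lambda_j({\sf D}v(X)-{\sf D}v_j(X_j))$.
Therefore in $h(0)$ we may replace ${\sf D}v_j(X_j)$ by $(\xi,p):={\sf D}v(X)$, with an error at most $C|{\sf D}Z(Y)|$.
Since $\sum\lambda_ja_j^2/v_j(X_j)=1/\hat v$, this gives
$$
h(0)\le\frac p2\Big(\frac1\tau-\sum\frac{\lambda_ja_j^2}{\tau_j}\Big)
+\frac{1+L+2|\xi|^2}{2}\Big(\frac1{\hat v}-\frac1{v(X)}\Big)+C|{\sf D}Z(Y)|.
$$
Now \eqref{eq:5.2} follows from $v(X)-\hat v=Z(Y)$ and the identity
$$
\sum\frac{\lambda_ja_j^2}{\tau_j}-\frac1\tau=\sum\lambda_j\tau_j\Big(\frac{a_j}{\tau_j}-\frac1\tau\Big)^2.
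\qquad\Box
$$
\begin{lemma}
\label{Lemma:5.2}
If $Z(Y)=0$ and $X$ is liquid, then \eqref{eq:5.1} holds.
\end{lemma}
{\bf Proof.}
Let ${\cal N}$ be the set of zeros of $Z$ for which $X$ is liquid,
and ${\cal O}$ the open set of those $Y$ for which $X$, $X_0$ and $X_1$ are all liquid.
By (g), $Z$ and $A$ are smooth in ${\cal O}$.

Let $Y\in{\cal N}$. Then ${\sf D}Z(Y)=0$, that is, ${\sf D}v_j(X_j)={\sf D}v(X)$.
The convex function $\tau-v$ has minimum zero and is positive at $X$, so its gradient at $X$ is not zero.
Hence the nonnegative function $\tau-v_j$ does not vanish at $X_j$. This shows that ${\cal N}\subset{\cal O}$.
Furthermore, $Y$ is a minimum point of $Z$, so $h(0)\ge0$ in Lemma~\ref{Lemma:5.1}.
Since $\partial_\tau v>0$, we obtain
\begin{equation}
\label{eq:5.3}
a_j(Y)=\tau_j/\tau\qquad\mbox{for all}\quad Y\in{\cal N}.
\end{equation}

Next we propagate the zeros of $Z$, following Bony \cite{Bony}.
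For smooth $F$, put ${\cal L}F(Y):=\Delta_yF(Y+A(Y)y)|_{y=0}$.
By Lemma~\ref{Lemma:5.1}, locally in ${\cal O}$,
\begin{equation}
\label{eq:5.4}
{\cal L}Z\le C(Z+|{\sf D}Z|).
\end{equation}
Let a closed ball with center $c$ and radius $R$ meet ${\cal N}$ only at a point $Y'$ of its boundary.
We claim that $Y'-c$ is orthogonal to $A(Y')y$ for all $y$.
Otherwise, for large $K$, the function $H(Y):=e^{-K|Y-c|^2}-e^{-KR^2}$ satisfies
${\cal L}H>C(|H|+|{\sf D}H|)$ in a small closed ball $B'\subset{\cal O}$ centered at $Y'$.
For small $\epsilon>0$, the function $Z-\epsilon H$ is positive on $\partial B'$ and zero at $Y'$.
At an interior minimum point we then have
$Z\le\epsilon H$, ${\sf D}Z=\epsilon{\sf D}H$ and ${\cal L}Z\ge\epsilon{\cal L}H$.
This contradicts \eqref{eq:5.4}, and the claim follows.

By \cite[Th\'eor\`eme~2.1]{Bony}, if a Lipschitz vector field is orthogonal to all such exterior normals of a relatively closed set,
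then every integral curve that meets the set is contained in it.
We apply this to ${\cal N}$ and the fields $Y\mapsto A(Y)y$.
Along their integral curves $\tau_0$ and $\tau_1$ are constant, so by \eqref{eq:5.3} the curves in ${\cal N}$ are straight lines. Hence
\begin{equation}
\label{eq:5.5}
Y\in{\cal N}\quad\Longrightarrow\quad Y+A(Y)y\in{\cal N}\quad\mbox{for all small $y$.}
\end{equation}

Now fix $Y\in{\cal N}$, and put $b_j:=\tau_j/\tau$ and $G:=(\Omega\setminus I(\tau^2))-x$.
The set $G$ is connected, because $n\ge2$ and $I(\tau^2)$ is a compact convex subset of $\Omega$.
Let $G'$ be the set of $y\in G$ such that $Y+A(Y)y\in{\cal N}$.
It contains $0$, and it is open by \eqref{eq:5.3} and \eqref{eq:5.5}.
For $y\in G'$, \eqref{eq:5.3} and $Z=0$ give
$$
v_j(x_j+b_jy,\tau_j)=b_j\,v(x+y,\tau),\qquad j=0,1.
$$
The right-hand side is positive and continuous on $G$.
So $x_j+b_jy\in\Omega_j$ for every limit $y\in G$ of points of $G'$, and $G'$ is closed in $G$.
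Therefore $G'=G$ and $b_jG\subset\Omega_j-x_j$. Taking convex hulls, we get
$$
b_j(\Omega-x)\subset\Omega_j-x_j,\qquad j=0,1.
$$
The Minkowski combinations of the two sides with weights $\lambda_j$ are both equal to $\Omega-x$.
Comparing support functions, we see that both inclusions are equalities. This implies \eqref{eq:5.1}.
$\Box$\vspace{5pt}
\newline
{\bf Proof of Theorem~\ref{Theorem:5.1}.}
Denote the given point by $Y^*=(X_0^*,X_1^*)$, and put $X^*=\sum\lambda_jX_j^*=(x^*,\tau^*)$.
By Lemma~\ref{Lemma:5.2}, we may assume that $X^*$ is not liquid but is a limit of liquid points.
Then $v(X^*)=\tau^*$, and $Z(Y^*)=0$ together with \eqref{eq:2.3} gives
\begin{equation}
\label{eq:5.6}
v_j(X_j^*)=\tau_j^*,\qquad j=0,1.
\end{equation}
Suppose that \eqref{eq:5.1} fails at $Y^*$.
Then it fails in a closed ball ${\cal K}=\{|Y-Y^*|\le\rho\}\subset D_0\times D_1$.
Put $W(Y):=w(x,\tau^2)$. By Lemma~\ref{Lemma:5.2},
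\begin{equation}
\label{eq:5.7}
Z>0\quad\mbox{in}\quad{\cal K}\cap\{W>0\}.
\end{equation}

We turn \eqref{eq:5.7} into a lower bound for $Z$ near the free boundary.
The barrier has a quadratic cut-off, as in Caffarelli's proof of directional monotonicity for the obstacle problem \cite{C2}.
Let $C_0$ be the constant in (e) for the points $(x,\tau^2)$ with $Y\in{\cal K}$.
Fix $q\in(1/2,1)$ such that $(1-q)C_0\le L/2$, and put
$$
B(Y):=W(Y)^q-|Y-Y^*|^2,\qquad
{\cal G}:=\{Y:|Y-Y^*|<\rho,\ 0<W(Y)<\eta\},
$$
where $\eta>0$ is small and $\eta^q\le\rho^2$.
Where $w>0$, by \eqref{eq:2.4} and (e) we have
$$
\Delta w^q=qw^{q-1}\Big(\Delta w-(1-q)\frac{|\nabla w|^2}{w}\Big)\ge\frac{qL}{2}w^{q-1}.
$$
Consequently, in ${\cal G}$,
\begin{equation}
\label{eq:5.8}
{\cal L}B\ge\frac{qL}{2}W^{q-1}-C,\qquad
|{\sf D}B|\le C\big(\delta(\eta)W^{q-1}+1\big),
\end{equation}
where $\delta(\eta):=\sup_{\cal G}|{\sf D}W|$ and the constants $C$ are independent of $\eta$.
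Since $W$ is of class $C^1$ and ${\sf D}W=0$ on $\{W=0\}$, we have $\delta(\eta)\to0$ as $\eta\to0$.

On the parts of $\partial{\cal G}$ where $W=0$ or $|Y-Y^*|=\rho$, we have $B\le0\le Z$.
On the compact set ${\cal K}\cap\{W=\eta\}$, the function $Z$ has a positive lower bound by \eqref{eq:5.7}.
So there is $\epsilon=\epsilon(\eta)>0$ such that $Z\ge\epsilon B$ on $\partial{\cal G}$.
We claim that, if $\eta$ is small enough, then
\begin{equation}
\label{eq:5.9}
Z\ge\epsilon B\quad\mbox{in}\quad{\cal G}.
\end{equation}
If not, $Z-\epsilon B$ has a negative minimum at some $Y\in{\cal G}$.
At this point $Z\le\epsilon W^q$ and ${\sf D}Z=\epsilon{\sf D}B$.
By Lemma~\ref{Lemma:5.1} and \eqref{eq:5.8}, the Laplacian of $y\mapsto(Z-\epsilon B)(Y+A(Y)y)$
is bounded above, near $y=0$, by a continuous function whose value at $y=0$ is at most
$$
\epsilon W^{q-1}\Big[C\big(\eta+\delta(\eta)+\eta^{1-q}\big)-\frac{qL}{2}\Big].
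$$
This number is negative for small $\eta$, independently of $\epsilon$.
A strictly superharmonic function has no local minimum, so \eqref{eq:5.9} holds.

Finally we compare the two sides of \eqref{eq:5.9}.
By (f), for every small $r>0$ there is $y$ with $|y|=r$ and $w(x^*+y,(\tau^*)^2)\ge Lr^2/2n$.
The point $Y$ with components $X_j=(x_j^*+y,\tau_j^*)$ belongs to ${\cal G}$ if $r$ is small.
By \eqref{eq:5.6} and the local boundedness of $\nabla^2w_j$, we have $w_j(x_j^*+y,(\tau_j^*)^2)\le Cr^2$.
Hence, by \eqref{eq:2.3},
$$
Z(Y)\le\sum\lambda_j\big(\tau_j^*-v_j(X_j)\big)\le Cr^2.
$$
Together with \eqref{eq:5.9}, this gives
$$
\epsilon\big[(Lr^2/2n)^q-2r^2\big]\le Cr^2\quad\mbox{for all small $r>0$,}
$$
which is impossible because $q<1$. Therefore \eqref{eq:5.1} holds at $Y^*$.
$\Box$\vspace{5pt}
\newline
{\bf Proofs of Theorem~\ref{Theorem:1.2} and Corollary~\ref{Corollary:1.1}.}
Suppose that equality holds in \eqref{eq:4.1} for some $x_j\in\Omega_j$, and put $\tau_j=\sqrt{s_j(x_j)}>0$.
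Then $X=(x,\sqrt{s(x)})$. So $Z(X_0,X_1)=0$, and $X$ is the limit of the liquid points $(x,\tau')$ with $\tau'\downarrow\tau$.
By Theorem~\ref{Theorem:5.1}, \eqref{eq:5.1} holds.

If $\Omega_0=\Omega_1=\Omega$, then \eqref{eq:5.1} implies $\tau_0=\tau_1$ by comparing volumes, and then $x_0=x_1$ since $\Omega$ is bounded.
Thus $\sqrt s$ is strictly concave, which is Theorem~\ref{Theorem:1.2}~(i).
It follows that $s$ has exactly one maximum point $x_*$, and that $I(t)$ is a strictly convex body for $0<t<T(\Omega)$.
Such a body has positive Lebesgue density at each of its boundary points.
By the theorem of Caffarelli \cite{C1}, near a free boundary point at which $I(t)$ has positive density
the free boundary is a $C^1$ hypersurface and the second derivatives of $w$ are continuous up to it.
It is then of class $C^\infty$ by the theorem of Kinderlehrer and Nirenberg \cite{KN}.
The only remaining free boundary point is $(x_*,T(\Omega))$, where the ice has density zero.
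This proves (ii) and (iii).

Theorem~\ref{Theorem:4.1} gives Corollary~\ref{Corollary:1.1}, except for the equality case.
If equality holds in \eqref{eq:4.2}, then it holds in \eqref{eq:4.1} at the maximum points of $s_0$ and $s_1$.
So $\Omega_0$ and $\Omega_1$ are homothetic by \eqref{eq:5.1}.
The converse follows from $T(x_0+k\Omega)=k^2T(\Omega)$.
$\Box$\vspace{5pt}

The last identity shows that the exponent in Corollary~\ref{Corollary:1.1}~(i) is optimal.
The exponent in Theorem~\ref{Theorem:1.2} is optimal in every single domain.
\begin{proposition}
\label{Proposition:5.1}
Under the assumptions of Theorem~{\rm\ref{Theorem:1.2}}, with $d(x):=\mbox{\rm dist}(x,\partial\Omega)$,
$$
\frac{L}{2n}\,d(x)^2\le s(x)\le\frac{4(1+L)^2}{\pi}\,d(x)^2,\qquad x\in\Omega.
$$
In particular, $s$ is not $p$\,-concave for any $p>1/2$.
\end{proposition}
{\bf Proof.}
The lower bound is in (f). Let $\ell$ be the distance to a supporting hyperplane of $\Omega$. The function
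$$
z(x,t):=(1+L)\int_0^t\mbox{erf}\Big(\frac{\ell(x)}{2\sqrt{t'}}\Big)dt'
\le\frac{2(1+L)}{\sqrt\pi}\,\ell(x)\sqrt t
$$
satisfies $\partial_tz-\Delta z=1+L$ in $D$ and $z\ge0$ on $\partial D$.
Since $\partial_tu-\Delta u\le1+L$ by \eqref{eq:2.4}, we have $u\le z$.
Choosing the hyperplane so that $\ell(x)=d(x)$ and taking $t=s(x)$, we get the upper bound.
A positive concave function in $\Omega$ is bounded below by a positive multiple of $d$, so $s^p$ is not concave for $p>1/2$.
$\Box$\vspace{5pt}

We finish with the filling of a hole by the porous medium equation.
Its final stage has been studied for radial holes in \cite{AG} and, by asymptotic and numerical methods, for elongated holes in \cite{AABL}.
\begin{theorem}
\label{Theorem:5.2}
Let $m>1$, let $\Omega$ be a bounded convex domain, and let $\varrho$ be the weak solution of
$$
\partial_t\varrho=\Delta\varrho^m\quad\mbox{in}\quad D,\qquad
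\varrho=1\quad\mbox{on}\quad\partial\Omega\times(0,\infty),\qquad
\varrho(\cdot,0)=0\quad\mbox{in}\quad\Omega.
$$
Then the hole $\{x\in\Omega:\varrho(x,t)=0\}$ is convex for every $t>0$,
the time at which the front reaches $x$ is a $(1/2)$\,-concave function of $x$,
and the time at which the hole closes satisfies \eqref{eq:4.2}.
\end{theorem}
{\bf Proof.}
The solution satisfies $0\le\varrho\le1$ and is continuous in $D$ (see \cite{V}).
It is non-decreasing in $t$, by comparison with its time translates.
Put $u(x,t):=\int_0^t(1-\varrho^m)\,dt'$.
Then $u(\cdot,t)\in H^1_0(\Omega)$ and $-\Delta u=\varrho$.
So $u\in C^1(D)$, and $u$ is bounded by $t$ and by the torsion function of $\Omega$.
Hence $u\in C(\overline D)$ and $u=0$ on $\partial D$.
Thus $u$ is a $\beta$-solution with $\beta(\theta)=\theta^{1/m}$, and the hole at time $t$ is $I(t)$.
Since $\beta$ is concave, Remark~\ref{Remark:3.1} and Theorem~\ref{Theorem:4.1} apply.
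$\Box$
\begin{remark}
\label{Remark:5.1}
The proof of Theorem~{\rm\ref{Theorem:5.1}} uses $L>0$, and we do not prove that the hole in Theorem~{\rm\ref{Theorem:5.2}} closes at a single point.
We also do not determine the limiting shape of the ice at $x_*$.
The two-phase Stefan problem, in which the enthalpy jumps inside the range of the temperature, does not satisfy \eqref{eq:3.3} and is not covered.
\end{remark}

\end{document}
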